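\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sL}{\mathsf L}
\newcommand{\sa}{\mathsf a}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stationary Euler flows with prescribed speed]{H\"older continuous stationary Euler flows with prescribed speed}
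\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choffrut and Sz\'ekelyhidi proved that a smooth stationary Euler flow on $\T^d$ is a weak limit of bounded stationary flows with any prescribed larger speed. We show that for $d\ge3$ these flows can be taken H\"older continuous, with any exponent below $1/7$ and with a prescribed smooth pressure. For $d\ge8$ we reach every exponent below $1/3$, and this threshold is optimal. For $d=2$ the approximation by continuous flows is never possible.
\end{abstract}

\maketitle

\section{Introduction}

The stationary Euler equations
\begin{equation}\label{e:euler}
\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
on $\T^d=\R^d/\mathbb Z^d$ have far more weak solutions than smooth ones. Building on \cite{DS09}, Choffrut and Sz\'ekelyhidi \cite{CS} expressed this as an $h$-principle: if $d\ge2$, $v_0$ is a smooth solution and $e>|v_0|^2$ is a smooth function, then $v_0$ is a limit in $H^{-1}$ of \emph{bounded} weak solutions with $|v|^2=e$ almost everywhere. They also noted that the methods which give H\"older continuous solutions of the time-dependent equations do not apply to \eqref{e:euler}.

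We study how regular the solutions in this $h$-principle can be, keeping the pointwise constraint on the speed. Put
$$
\alpha_d=\tfrac17\quad\text{for }3\le d\le7,\qquad \alpha_d=\tfrac13\quad\text{for }d\ge8 .
$$

\begin{theorem}\label{t:main}
Let $d\ge3$ and $0<\alpha<\alpha_d$. Let $(v_0,p_0)$ be a smooth solution of \eqref{e:euler} on $\T^d$, and let $e>|v_0|^2$ be smooth. For every $\sigma>0$ there are infinitely many $v\in C^\alpha(\T^d;\R^d)$ such that
$$
|v(x)|^2=e(x)\ \text{ for all }x\in\T^d,\qquad \|v-v_0\|_{H^{-1}}<\sigma,
$$
and $v$ solves \eqref{e:euler} in the sense of distributions with the smooth pressure
\begin{equation}\label{e:pressure}
p=p_0-\tfrac1d\,(e-|v_0|^2).
\end{equation}
\end{theorem}

The restriction $d\ge3$ is necessary, and the exponent $1/3$ cannot be raised.

\begin{theorem}\label{t:fail}
Let $(v_0,p_0)$ be a smooth solution of \eqref{e:euler}, and let $e>|v_0|^2$ be smooth.
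\begin{enumerate}
\item[(i)] If $d\ge3$, $\alpha>1/3$ and $v_0\cdot\nabla(e-|v_0|^2)\not\equiv0$, then for small $\sigma$ no $v\in C^\alpha$ has the properties listed in Theorem \ref{t:main}.
\item[(ii)] If $d=2$, then for small $\sigma$ there is no continuous divergence-free $v$ with $|v|^2=e$ and $\|v-v_0\|_{H^{-1}}<\sigma$.
\end{enumerate}
\end{theorem}

Thus the $h$-principle of \cite{CS} holds for continuous flows exactly when $d\ge3$, and for $d\ge8$ the threshold in Theorem \ref{t:main} is Onsager's exponent. We do not decide the range $1/7\le\alpha\le1/3$ for $3\le d\le7$, nor the endpoint $\alpha=1/3$ for $d\ge8$. Part (i) of Theorem \ref{t:fail} uses the prescribed pressure.

\smallskip

The closest earlier work on regularity is by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They construct steady flows on $\T^3$ with a small H\"older exponent and with prescribed topology, weakly close to a given field, but they prescribe neither the speed nor the pressure. Huang \cite{Hu} extended \cite{CS} to equations with source terms, again in $L^\infty$. Tione \cite{Ti} proves that planar steady flows with constant pressure are rigid, and reports an observation of Drivas and Isett that the time-dependent pressureless system is flexible for small H\"older exponents.

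Our proof is an iteration of the kind introduced in \cite{DS13}. If the coordinate along the flow is read as time, the constraint $|v|^2=e$ turns the streamwise momentum equation into a local energy balance. So we must correct an energy flux as well as a Reynolds stress, as in the work of Isett \cite{Is22} and De Lellis and Kwon \cite{DK} on the local energy inequality. The exponent $1/7$ comes from the same discretization as in \cite{DK}. Our building blocks, which we call sheets, are variants of the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS}.

The gluing by which Isett \cite{Is18} reached $1/3$ needs exact local solutions, and these are not available here because the system is overdetermined. For $d\ge8$ we use three other devices. The sheets are invariant along the directions of the four preceding generations, so that these do not deform them. Their velocities are chosen so that they exchange almost no energy with the preceding shear. Finally, the fluxes between sheets are rerouted so that the new error is nearly constant along streamlines.

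\section{The differential inclusion and the iteration}

Let $\mathcal Z$ be the space of pairs $(m,T)$, where $m\in\R^d$ and $T$ is a symmetric trace-free matrix. A field $(m,T):\T^d\to\mathcal Z$ is \emph{solenoidal} if $\dv m=0$ and $\dv T=0$. For a unit vector $y$ put
$$
F(y)=F_e(y)=\bigl(\sqrt e\,y,\ e\,(y\otimes y-\tfrac1d\Id)\bigr),\qquad K_e=F_e(\Sp).
$$
By \cite[Lemma 3]{DS10} the convex hull is $K_e^{co}=\{m\otimes m-T\le\frac ed\Id\}$. We prove the following statement, which applies to every smooth strict subsolution.

\begin{theorem}\label{t:gen}
Let $d\ge3$ and $0<\alpha<\alpha_d$. Let $e>0$ and $\bar Z$ be smooth, with $\bar Z(x)\in\operatorname{int}K^{co}_{e(x)}$ for all $x$. For every $\sigma>0$ there is $u\in C^\alpha(\T^d;\Sp)$ such that $F(u)-\bar Z$ is solenoidal and $\|F(u)-\bar Z\|_{H^{-1}}<\sigma$.
\end{theorem}

To deduce Theorem \ref{t:main}, take $\bar Z=(v_0,\,v_0\otimes v_0-\frac1d|v_0|^2\Id)$ and $v=\sqrt e\,u$. Then $F(u)-\bar Z$ is solenoidal exactly when \eqref{e:euler} holds with the pressure \eqref{e:pressure}. Since $v\ne v_0$, letting $\sigma\to0$ gives infinitely many solutions.

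\subsection{Scales}

Let $u:\T^d\to\Sp$ be smooth, $P=\Id-u\otimes u$, $0<\delta\le1$ and $\tau>0$. At $x\in\T^d$ we use the norm
$$
|h|_x=\tau^{-1}\bigl(|h|+\delta^{-1}|P(x)h|\bigr),
$$
whose unit ball has length about $\tau$ along $u$ and width about $\delta\tau$. Let $|D^kf|_x$ be the corresponding norm of the $k$-th derivative at $x$, and put
$$
[f]=\sup_{k\ge1}\,\sup_x\,k!^{-2}|D^kf|_x,\qquad \|f\|=\sup|f|+[f].
$$
We call $(u,\delta,\tau)$ a \emph{scale} if $[u]\le\delta$. Distances refer to lengths of curves in these norms, unless they are called Euclidean.

For a scale, $|h|_x\le(1+\dist(x,x'))|h|_{x'}$. Let $\rho\le1/100$. Normalizing Gevrey bump functions centred on a maximal $\rho/10$-separated set, as in \cite[\S1.4]{Ho}, gives a partition of unity which we call a \emph{$\rho$-partition}. Its members satisfy $|D^k\psi|_x\le(C/\rho)^kk!^2$, their supports have diameter at most $\rho$, and a set of diameter at most $\rho$ meets at most $N_0(d)$ of these supports.

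We write $f=O(a)$ if $|D^kf|_x\le C^{k+1}k!^2a$ for all $k\ge0$, and $Df=O(a)$ if this holds for all $k\ge1$. A bound \emph{on a set} means that $x$ ranges over that set. These are Gevrey bounds of order $2$. They obey the usual rules under products and under composition with fixed analytic or Gevrey maps \cite[\S1.4]{Ro}, and $Df=O(a)$ implies that $\delta\tau\nabla f$ and $\tau u\cdot\nabla f$ are $O(a)$. In particular no derivatives will be lost in the iteration.

Two numbers $\Gamma,r>0$, depending only on $d$, are fixed in Section \ref{s:sheets}. Constants $C$ depend only on $d$ and on the given function $e$. We then choose $\kappa>0$ small in terms of all these constants, then $\theta\in(0,\kappa)$ small, and we put
$$
\eps=\kappa\theta^3 .
$$
Each stage of the iteration is carried out under the assumptions
\begin{equation}\label{e:standing}
\delta\le\theta^{30},\qquad\tau\le\theta^{30}\delta^2,\qquad C^{-1}\le e\le C,\qquad De=O(\tau).
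\end{equation}
Terms of size $O(\theta^{20})$ are called \emph{negligible}, and $\approx$ means equality up to such terms.

\subsection{Coordinates near the constraint set}

Let $\mathcal X_u$ be the space of quadruples $X=(X_1,\dots,X_4)=(A,R,\phi,M)$, where $A,\phi\perp u$ are vectors, $R$ is symmetric with $Ru=0$, and $M\in\R$. A \emph{section} is a smooth field with values in $\mathcal X_{u(x)}$. Define $\cN=\cN_u:\mathcal Z\to\mathcal X_u$ by
$$
\cN(\sqrt e\,m,eT)=\Bigl(\frac{Pm}\delta,\ \frac{PTP}{\delta^2},\ \frac{2P(m-Tu)}{\delta^3},\ \frac{4(u\cdot Tu-2u\cdot m)}{\delta^4}\Bigr).
$$
Replacing $\delta$ by $\varsigma\delta$ multiplies $X_k$ by $\varsigma^{-k}$. With $a\odot b=a\otimes b+b\otimes a$, the inverse of $\cN$ is given by
\begin{equation}\label{e:inv}
\begin{aligned}
m&=\delta A-\bigl(\tfrac12\delta^2\tr R+\tfrac18\delta^4M\bigr)u,\\
T&=\delta^2R+\bigl(\delta A-\tfrac12\delta^3\phi\bigr)\odot u-\delta^2(\tr R)\,u\otimes u .
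\end{aligned}
\end{equation}
Put $\mu(z)=(z,z\otimes z,|z|^2z,|z|^4)$. The linear map $S_w$ with $S_w\mu(z)=\mu(z+w)-\mu(w)$ has inverse $S_{-w}$, and it is given by
\begin{equation}\label{e:S}
\begin{aligned}
S_wX=\bigl(&A,\ \ R+A\odot w,\ \ \phi+2Rw+(\tr R)w+|w|^2A+2(A\cdot w)w,\\
&M+4\phi\cdot w+4w\cdot Rw+2|w|^2\tr R+4|w|^2A\cdot w\bigr).
\end{aligned}
\end{equation}
If $y=u+\delta z$ is a unit vector, then $\cN(F(y)-F(u))=(Pz,Pz\otimes Pz,|z|^2Pz,|z|^4)$ and $Pz=z+\frac\delta2|z|^2u$. Such elements with $|z|\le1$ span $\mathcal X_u$, uniformly in $\delta$. Hence, for a unit field $U=u+\delta w+O(\delta^2)$ with $w=O(1)$,
\begin{equation}\label{e:rebase}
\cN_u(F(U)-F(u))\approx\mu(w),\qquad \cN_U\cN_u^{-1}\approx S_{-w}.
\end{equation}

\subsection{The iteration}

A \emph{state} $(u,\delta,\tau,X)$ is a scale together with a section. It \emph{represents} the field $F(u)+\cN^{-1}X$. Put $\varrho=\kappa^3\theta^6$ if $d\le7$ and $\varrho=\kappa^2\theta^2$ if $d\ge8$. Put $\Gamma_0=2\Gamma+2$ if $d=3$ and $\Gamma_0=\Gamma$ otherwise.

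\medskip
\noindent{\bf Iteration Property (I).} There are classes of \emph{admissible} states of index $q=0,1,\dots$, all with $X=O(1)$, such that the following holds.
\begin{enumerate}
\item[(I1)] If $u$ is real analytic and null-homotopic, and $X$ is real analytic with $|X-(0,P,0,\Gamma_0)|\le\theta^{20}$, then $(u,\delta,\tau,X)$ is admissible of index $0$ for all small $\tau$.
\item[(I2)] Assume \eqref{e:standing}. Let $(u,\delta,\tau,X)$ be admissible of index $q$, and let $\Delta\approx0$ be a section. Then there is an admissible state $(U,\delta',\tau',X')$ of index $q+1$, with $|U-u|\le C\delta$, whose field differs from that of $(u,\delta,\tau,X+\Delta)$ by a solenoidal field. Here $\tau'=\varrho\tau$ and $\delta'=\theta\delta$, except that $\delta'=\delta$ if $d=3$ and $q=0$.
\end{enumerate}

The iteration starts from the next result, which is proved in Section \ref{s:first}.

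\begin{proposition}\label{p:first}
Let $d\ge3$, let $e>0$ be smooth, and let $Z$ be continuous with $Z(x)\in K^{co}_{e(x)}$. There are a null-homotopic real analytic map $u:\T^d\to\Sp$ and a solenoidal trigonometric polynomial $W$ for which $\|Z+W-F(u)\|_{C^0}+\|W\|_{H^{-1}}$ is arbitrarily small.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:gen}, assuming {\rm(I)} and Proposition \ref{p:first}]
Take $\theta$ so small that $\theta^{1-\alpha}<\varrho^\alpha$, which is possible because $\alpha<\alpha_d$. Let $\delta_0\le\theta^{30}$ be small, and let $\delta_q,\tau_q$ evolve as in (I2). Let $e_q$ and $\bar Z_q$ be the Fourier series of $e$ and $\bar Z$ truncated to frequencies at most $1/\delta_q$. We construct admissible states such that the fields $Z_q$ which they represent, with $e_q$ in place of $e$, make $Z_q-\bar Z_q$ solenoidal.

\smallskip
{\bf Step 1: The first state.} By \eqref{e:inv}, $F(u)+\cN^{-1}(0,P,0,\Gamma_0)=\Theta F(u)$ for every $u$, where
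$$
\Theta(m,T)=\bigl((1-\tfrac{d-1}2\delta_0^2-\tfrac18\Gamma_0\delta_0^4)\,m,\ (1-d\delta_0^2)\,T\bigr).
$$
For small $\delta_0$ the field $\Theta^{-1}\bar Z_0$ takes values in $K^{co}_{e_0}$. Proposition \ref{p:first}, applied to it, gives $u_0$ and $W$ with $\|W\|_{H^{-1}}\le\delta_0$ such that $Z_0=\bar Z_0+\Theta W$ is represented by a state as in (I1). Fix a small $\tau_0\le\theta^{30}\delta_0^2$.

\smallskip
{\bf Step 2: Induction.} The ratio $\tau_q/\delta_q^2$ does not increase, and $\tau_q\le\delta_{q+1}$. So \eqref{e:standing} holds at the $q$-th scale for both $e_q$ and $e_{q+1}$. Since $e$ and $\bar Z$ are smooth and $\delta_0$ is small, $e_{q+1}-e_q$ and $\bar Z_{q+1}-\bar Z_q$ are $O(\delta_q^5)$. Hence, with $e_{q+1}$ in place of $e$, the field $Z_q+\bar Z_{q+1}-\bar Z_q$ is represented by $(u_q,\delta_q,\tau_q,X_q+\Delta)$, where $\Delta=O(\delta_q)$. Now (I2) gives the next state.

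\smallskip
{\bf Step 3: Convergence.} We have $|u_{q+1}-u_q|\le C\delta_q$ and $|\nabla u_q|\le2/\tau_q$. Thus $\|u_{q+1}-u_q\|_{C^\alpha}\le C\delta_q^{1-\alpha}\tau_{q+1}^{-\alpha}$, which is summable. Let $u\in C^\alpha$ be the limit. Then $|Z_q-F(u)|\le C\delta_q$, so $F(u)-\bar Z$ is solenoidal. Its $H^{-1}$ norm is at most $C\delta_0+\|\bar Z_0-\bar Z\|_{H^{-1}}$, which is less than $\sigma$ for small $\delta_0$.
\end{proof}

Section \ref{s:sheets} describes a general stage of the iteration. Property (I) is then proved for $d\le7$ in Section \ref{s:low} and for $d\ge8$ in Section \ref{s:high}.

\section{Plane waves and the first approximation}\label{s:first}

We use potentials of the type constructed by Rai\c t\u a \cite{Ra}. If $\cA(\eta)$ is a matrix of linear forms in $\eta$, put
\begin{equation}\label{e:pot}
Q=\det(\cA\cA^T),\qquad \cB=\cA^T\operatorname{adj}(\cA\cA^T),\qquad\text{so that}\quad \cA\,(Q-\cB\cA)=0 .
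\end{equation}
The symbol $\cA(\eta)(m,T)=(m\cdot\eta,T\eta)$ is onto for $\eta\neq0$, so $Q(\eta)\ne0$. Let $c$ be smooth, supported in a small ball, with values in the complexified kernel of $\cA(\eta)$. Then
\begin{equation}\label{e:wave}
(Q-\cB\cA)(\nabla)\bigl[Q(i\lambda\eta)^{-1}c(x)e^{i\lambda\eta\cdot x}\bigr]
\end{equation}
is solenoidal, has support in $\supp c$, and differs from $c(x)e^{i\lambda\eta\cdot x}$ by a term that tends to zero uniformly as $\lambda\to\infty$. Note that $F(y)-F(y')\in\ker\cA(\eta)$ whenever $y,y'\perp\eta$.

\begin{proof}[Proof of Proposition \ref{p:first}]
We may make arbitrarily small uniform errors, and add smooth solenoidal fields that are arbitrarily small in $H^{-1}$. By a partition of unity we may assume $Z=\sum_l\mu_lF(a_l)$. Here the $a_l$ are finitely many constant unit vectors, and the weights are smooth, with $\mu_l\ge0$, $\mu_0>0$ and $\sum\mu_l=1$.

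Starting from $u=a_0$, it suffices to show that a sum $\mu F(u)+\mu'F(a)$, with $u$ continuous, $\mu>0$ and $\mu'\ge0$, can be replaced by $(\mu+\mu')F(\tilde u)$, with $\tilde u$ continuous and homotopic to $u$. At the end we truncate Fourier series and normalize $u$.

\smallskip
{\bf Step 1: Removing antipodal pairs.} We may assume that $u$ is smooth and, by Sard's theorem, that $-a$ is a regular value. Then $\Sigma=u^{-1}(-a)$ is a compact curve, possibly empty or disconnected. For small $\ell$ the compact set $\Sigma+[-\ell,\ell]a$ misses $u^{-1}(a)$, and it has measure zero since $d\ge3$. Let $\chi$ be the mollification at length $\rho$ of
$$
x\mapsto\sup\bigl\{(1-|t|/\ell)_+:\ x+ta\text{ is within Euclidean distance }2\rho\text{ of }\Sigma\bigr\},
$$
with $\sup\emptyset=0$. Then $\chi=1$ near $\Sigma$, $|a\cdot\nabla\chi|\le1/\ell$, and $|\supp\chi|\to0$ as $\rho\to0$.

Put $\mu_+=(1-\chi)\mu'$ and $\mu_-=\chi\mu'$. Replacing $\mu'F(a)$ by $\mu_+F(a)+\mu_-F(-a)$ adds $(b,0)$, where $b=-2\sqrt e\,\mu_-a$. Both $b$ and $\dv b$ tend to zero in $L^{2d}$, so $\nabla\Delta^{-1}\dv b\to0$ uniformly. The replacement is therefore allowed. Now $\mu_\pm$ vanishes near $\{u=\mp a\}$.

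\smallskip
{\bf Step 2: Merging along great circles.} Choose continuous $\psi_\pm:\T^d\to[0,1]$, equal to $1$ on $\supp\mu_\pm$ and to $0$ on $\{u=\mp a\}$. For $s\in[0,1]$ let $\gamma(x,\pm s)$ be the normalization of $(1-s\psi_\pm)u\pm s\psi_\pm a$. This defines a continuous map $\gamma:\T^d\times[-1,1]\to\Sp$.

Given $\epsilon>0$, cover $\T^d$ by small Euclidean balls $B_j$ with centres $x_j$ and with overlap bounded in terms of $d$, such that $|\gamma(x,s)-\gamma(x_j,s)|\le\epsilon$ on $B_j$. Split $\mu_\pm$ by a subordinate partition of unity. We absorb the pieces one at a time into a term $\nu F(\gamma(x,s(x)))$ with $s$ continuous, starting from $\nu=\mu$ and $s=0$.

Consider a piece $\nu'F(\pm a)$ supported in $B_j$, and put $t=\nu'/(\nu+\nu')$. As in Gromov's convex integration \cite{Gr}, take a continuous $\beta(t,\vt)\in[0,1]$, $2\pi$-periodic in $\vt$, with $\beta(0,\cdot)=0$ and with $\beta(t,\cdot)$ within $\epsilon$ of the indicator of $[0,2\pi t]$ in $L^1(0,2\pi)$. Put
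$$
\tilde s(x,\vt)=s+(\pm1-s)\beta(t,\vt),\qquad G(x,\vt)=(\nu+\nu')F(\gamma(x,\tilde s)).
$$
The mean $\av G$ in $\vt$ equals $\nu F(\gamma(x,s))+\nu'F(\pm a)$, up to an error $C\epsilon$ supported in $B_j$. Choose a unit vector $\eta\perp u(x_j),a$. The field $G-\av G$ is supported in $B_j$ and lies within $C\epsilon$ of $\ker\cA(\eta)$.

Project it onto this kernel, approximate it by a trigonometric polynomial in $\vt$ with zero mean and coefficients in $C_c^\infty(B_j)$, and apply \eqref{e:wave}. For large $\lambda$ we obtain a solenoidal field, as small in $H^{-1}$ as we wish, which equals $(G-\av G)(x,\lambda\eta\cdot x)$ up to an error $C\epsilon$ supported in $B_j$. So the piece is absorbed, with $s$ replaced by $\tilde s(x,\lambda\eta\cdot x)$. By bounded overlap the total error is at most $C\epsilon$, and the final map $\gamma(x,s(x))$ is homotopic to $u$.
\end{proof}

\section{Sheets and their correctors}\label{s:sheets}

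Fix a scale satisfying \eqref{e:standing} and a number $\Lambda\in[\theta^{-2},\eps^{-1}]$.

\subsection{Configurations}

A \emph{configuration} consists of the following data, where $N\ge d^2$ depends only on $d$.
\begin{enumerate}
\item[(a)] A partition of unity by \emph{patches} $\varphi_j\ge0$, with $\varphi_j=O(1)$. Each support has Euclidean diameter below $1/10$ and meets at most $N$ supports.
\item[(b)] For each patch, between $1$ and $N$ \emph{families} $i$, each with a unit vector field $\xi_i\perp u$, $\xi_i=O(1)$, defined near the support of the patch. We write $\varphi_i$ for the patch of $i$, and $D_i=\supp\varphi_i$.
\item[(c)] A set $\cE$ of \emph{phases} $\nu$, each with a constant unit vector $\hat\eta_\nu$. Each family has either one \emph{own} phase, or two with orthogonal vectors. Any two families with $D_i\cap D_{i'}\neq\emptyset$ \emph{share} one phase. If $\cE_i$ is the set of own and shared phases of $i$, we require
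\begin{equation}\label{e:orth}
\hat\eta_\nu\cdot u=O(\eps\delta),\qquad\hat\eta_\nu\cdot\xi_i=O(\eps)\qquad\text{on }D_i,\ \text{ for }\nu\in\cE_i .
\end{equation}
\end{enumerate}

Let $D_\nu$ be the union of the sets $D_i$ with $\nu\in\cE_i$. Each $D_\nu$ meets at most $N_1(N)$ of these sets. Put $\eta_\nu=\lambda_\nu\hat\eta_\nu$, with $\lambda_\nu\in[100,101]$ for own phases and $\lambda_\nu\in[1,2]$ for shared ones. We can choose the $\lambda_\nu$ so that
\begin{equation}\label{e:dio}
\Bigl|\sum_\nu n_\nu\eta_\nu\Bigr|\ge c\,|n|^{-N_1-1}\qquad\text{if }0\ne n\in\mathbb Z^{\cE}\text{ and }\bigcap_{n_\nu\ne0}D_\nu\neq\emptyset ,
\end{equation}
with $c=c(N)>0$. Indeed, choose them one after the other. Each $n$ whose last nonzero entry is $n_\nu$ excludes an interval of values $\lambda_\nu$ of length at most $2c|n|^{-N_1-1}$. These lengths add up to less than $1$ for small $c$.

\subsection{Two-scale fields}

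A \emph{two-scale field} is a smooth function $f(x,\vt)$ of $x\in\T^d$ and $\vt\in(\R/2\pi\mathbb Z)^{\cE}$ which does not depend on $\vt_\nu$ when $x\notin D_\nu$. For such fields $O(\cdot)$ includes derivatives in $\vt$, measured in the maximum norm, and $\av f$ is the mean in $\vt$. At each $x$ only boundedly many $\vt_\nu$ matter, so Fourier multipliers in $\vt$ of polynomial growth preserve the bound $O(a)$. Lifting each $D_\nu$ to $\R^d$, we set
$$
f^\flat(x)=f\Bigl(x,\bigl(\tfrac{\Lambda}{\delta\tau}\,\eta_\nu\cdot x\bigr)_\nu\Bigr),\qquad
\nabla_\vt=\sum_\nu\eta_\nu\partial_{\vt_\nu},\qquad\tilde\nabla=\nabla_\vt+\frac{\delta\tau}\Lambda\nabla_x .
$$
Then $\nabla f^\flat=\frac\Lambda{\delta\tau}(\tilde\nabla f)^\flat$. Put also
$$
\tilde D=\delta^{-1}u\cdot\tilde\nabla,\qquad\sL=\tau\nabla u=O(1),\qquad\sa=\tau\delta^{-1}(u\cdot\nabla)u=O(1),
$$
where $\sL h=\tau(h\cdot\nabla)u$. The \emph{residual} of a two-scale section $X=(A,R,\phi,M)$ is $\cR X=(r_1,r_2,r_3)$, where
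\begin{align*}
r_1&=\tilde\nabla\cdot A,\\
r_2&=P\bigl(\tilde DA+\tilde\nabla\cdot R\bigr)+\Lambda^{-1}\bigl(\sL A+(\tr\sL)A\bigr),\\
r_3&=\tilde D\tr R+\tilde\nabla\cdot\phi+\Lambda^{-1}\bigl(2R:\sL+\tr\sL\,\tr R+2\sa\cdot A\bigr).
\end{align*}
These are the balances of mass, momentum and energy in a frame moving with $u$. The operator $\cR$ commutes with $\av\cdot$. Write $\dv_\vt X=(\nabla_\vt\cdot A,\nabla_\vt\cdot R,\nabla_\vt\cdot\phi)$. By \eqref{e:orth} and $\eps\le1/\Lambda$,
\begin{equation}\label{e:res}
\cR X=\dv_\vt X+O(a/\Lambda)\qquad\text{if }X=O(a).
\end{equation}

\begin{lemma}\label{l:corr}
Let $X=O(1)$ be a two-scale section with $\av X=0$ and $\cR X=O(a_0)$, where $\theta^{20}\le a_0\le1$. Then there is a two-scale section $V=O(a_0)$ with $\av V=0$ such that $(\cN^{-1}(X+V))^\flat$ is solenoidal.
\end{lemma}

\begin{proof}
Take a $\frac1{100}$-partition. On the support of a member $\psi$ fix a point $x_0$, and write $u_0,P_0,\cN_0$ for the values at $x_0$. Use coordinates $x=x_0+\tau(tu_0+\delta y)$, $y\perp u_0$, in which $O(\cdot)$ means ordinary Gevrey bounds. The two-scale derivatives in these coordinates are
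$$
\tilde\partial=(\tilde\partial_t,\tilde\nabla_y)=\sum_\nu\bigl(\delta^{-1}\eta_\nu\cdot u_0,\ P_0\eta_\nu\bigr)\partial_{\vt_\nu}+\Lambda^{-1}(\partial_t,\nabla_y).
$$
Let $Y=\cN_0\cN^{-1}X$. By \eqref{e:inv}, the two-scale divergence $\tilde\nabla\cdot(\cN^{-1}X)$ is a constant invertible matrix times $\cA_\delta(\tilde\partial)Y$, where
$$
\cA_\delta(\tilde\partial)(A,R,\phi,M)=
\begin{pmatrix}
\tilde\nabla_y\cdot A-\frac12\delta^2\tilde\partial_t(\tr R+\frac14\delta^2M)\\[2pt]
\tilde\nabla_y\cdot R+\tilde\partial_t(A-\frac12\delta^2\phi)\\[2pt]
\tilde\nabla_y\cdot\phi+\tilde\partial_t(\tr R-\frac14\delta^2M)
\end{pmatrix}.
$$
The third row comes from subtracting the $u_0$-component of the equation for $T$ from the equation for $m$.

Put $b=P_0u/\delta$. Freezing $e$ changes $Y$ by $O(\tau/\delta^2)$, so \eqref{e:rebase} gives $Y\approx S_bX$. Also $\nabla_yb\approx\sL$, $(\partial_t+b\cdot\nabla_y)b\approx\sa$ and $\tilde\partial_t+b\cdot\tilde\nabla_y\approx\tilde D$. The product rule and \eqref{e:S} now give
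$$
\cA_\delta(\tilde\partial)Y\approx\bigl(r_1,\ r_2+r_1b,\ r_3+2b\cdot r_2+|b|^2r_1\bigr)=O(a_0).
$$

Let $n\neq0$ be a Fourier mode which occurs on $\supp\psi$. Put $\eta=\sum n_\nu\eta_\nu$ and $\hat n=(\delta^{-1}\eta\cdot u_0,P_0\eta)$. Then $|\hat n|\le C|n|$, and \eqref{e:dio} holds. We claim that $\cA_\delta(\hat n)$ has a right inverse of norm at most $C|n|^C$. Fix a large constant $C_1$.

If $\delta\le C_1^{-1}|n|^{-C_1}$, then $|P_0\eta|\ge|\eta|/2$. The triangular system $\cA_0(\hat n)$ can be solved successively for $A$, $R$ and $\phi$, and $\cA_\delta(\hat n)$ is a small perturbation of it. Otherwise $1/\delta\le C_1|n|^{C_1}$. Then we use that $\cA_\delta(\hat n)$ is the surjective map $(m,T)\mapsto(m\cdot\eta,T\eta)$, composed with isomorphisms which are bounded, together with their inverses, by powers of $1/\delta$. This proves the claim.

Define $Q$ and $\cB$ from $\cA_\delta$ by \eqref{e:pot}, and let $Q_\vt$ be the multiplier $Q(i\hat n)$. By the claim, $Q_\vt^{-1}$ has polynomial growth on fields of mean zero. The field
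$$
\Pi_\psi=(Q-\cB\cA_\delta)(\tilde\partial)\,Q_\vt^{-1}(\psi Y)
$$
is supported in $\supp\psi$, has mean zero, and is annihilated by $\cA_\delta(\tilde\partial)$. If $X=O(a)$, then
$$
\psi Y-\Pi_\psi=\cB(\tilde\partial)Q_\vt^{-1}\cA_\delta(\tilde\partial)(\psi Y)+\bigl(Q_\vt-Q(\tilde\partial)\bigr)Q_\vt^{-1}(\psi Y)=O(a_0+a/\Lambda).
$$
Hence $X^{(1)}=X-\sum_\psi\cN\cN_0^{-1}\Pi_\psi$ is $O(a_0+a/\Lambda)$, and $\cN^{-1}X^{(1)}$ has the same two-scale divergence as $\cN^{-1}X$. So the construction can be repeated. After ten steps $X^{(10)}=O(a_0)$, and we take $V=-X^{(10)}$.
\end{proof}

\subsection{Profiles}

Put $\vt_{i\nu}=0$ for the own phases of $i$. For a phase shared by $i$ and $i'$, let one of $\vt_{i\nu},\vt_{i'\nu}$ be $0$ and the other $\pi$. For $s=1,\dots,6$ set
$$
\Omega_i^s=\bigl\{(x,\vt):\ \varphi_i(x)\ge(2^sN)^{-1},\ \ |\vt_\nu-\vt_{i\nu}|\le s/4\text{ for all }\nu\in\cE_i\bigr\}.
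$$
The shared phases make the sets $\Omega_i^6$ pairwise disjoint.

Fix Gevrey functions $\chi$ and $\beta$ with values in $[0,1]$. The function $\chi$ vanishes near $[0,\frac1{2N}]$ and equals $1$ on $[\frac1N,1]$. The bump $\beta\not\equiv0$ is supported in $(-\frac1{50},\frac1{50})$. Put $\chi_i=\chi(\varphi_i)$ and $\Sigma_k=\sum_j\chi(\varphi_j)^k\in[1,N]$, where $j$ runs over the patches. Let $\nu_i$ be an own phase of $i$, and define the \emph{sheets}
\begin{equation}\label{e:f}
f_i=\chi_i\prod_{\nu\in\cE_i\setminus\{\nu_i\}}\beta(\vt_\nu-\vt_{i\nu})\ \sum_{l=1}^4a_{il}(x)\,\beta\Bigl(\frac{\vt_{\nu_i}-l/20}{\varpi_l}\Bigr),\qquad w=\sum_if_i\xi_i .
\end{equation}
Here $\varpi_1=\varpi_2=1$ and $\varpi_3=\varpi_4=\varpi\in(0,1)$, and $f_i$ is supported in the interior of $\Omega_i^1$.

\begin{lemma}\label{l:prof}
There are $\Gamma,\varpi,r_0>0$, depending only on $N$, with the following property. Let $g_i:D_i\to\R^4$ take values within $r_0$ of
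$$
\mathcal K=\bigl\{(0,s,0,\Gamma s'):\ s,s'\in[\tfrac1{4N},2]\bigr\}.
$$
Then there are amplitudes $a_{il}$, given by one of finitely many fixed analytic functions of $(g_{ik}/\Sigma_k)_{k=1}^4$, such that $\av{f_i^k}=\chi_i^kg_{ik}/\Sigma_k$ for $k=1,\dots,4$.
\end{lemma}

\begin{proof}
We have $\av{f_i^k}=\chi_i^k\av{\beta^k}^{\#\cE_i}\sum_l\varpi_la_{il}^k$, and $\#\cE_i\le N^2+1$. Consider first the targets $(0,s,0,\Gamma s')$ with $s,s'\in[\frac1{4N^2},2]$. Take $a_i=(\sqrt{A_1},-\sqrt{A_1},\sqrt{A_2},-\sqrt{A_2})$ with $0<A_1<A_2$. The odd moments vanish. As $A_2/A_1$ runs from $1$ to $\infty$, the ratio
$$
(A_1^2+\varpi A_2^2)/(A_1+\varpi A_2)^2
$$
increases strictly from $1/(1+\varpi)$ to $1/\varpi$. So if first $\Gamma$ is large and then $\varpi$ is small, the even moments determine $A_1,A_2$ uniquely and continuously. The four amplitudes are distinct, so the Jacobian of the moment map is a nonzero multiple of a Vandermonde determinant. The inverse function theorem gives an analytic inverse near this compact set of targets.
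\end{proof}

\subsection{One stage}

For a unit vector $\xi\perp u$ and $g\in\R^4$ put
$$
\cM_\xi(g)=(g_1\xi,\ g_2\,\xi\otimes\xi,\ g_3\xi,\ g_4).
$$
The part of the state which is left for later stages is a section $B=(0,B_2,0,B_4)=O(1)$. We require $2B_2\xi_i+(\tr B_2)\xi_i=\gamma\xi_i$ for all $i$, with a constant $\gamma\in[0,2]$. By \eqref{e:S},
$$
\mu(w)+S_wB=B+J\mu(w),\qquad J(A,R,\phi,M)=(A,R,\phi+\gamma A,M+2\gamma\tr R).
$$
Suppose that on the support of each patch a section $X$ can be written as
\begin{equation}\label{e:dec}
X=B+J\sum_i\cM_{\xi_i}(g_i)+O(\eps),\qquad g_i=O(1),\quad\dist(g_i,\mathcal K)\le r_0/2,
\end{equation}
where $i$ runs over the families of that patch. Define $w$ by Lemma \ref{l:prof}. The sheets have disjoint supports, so $\mu(w)=\sum_i\cM_{\xi_i}(f_i,f_i^2,f_i^3,f_i^4)$. Therefore
$$
E^0:=X-B-J\av{\mu(w)}=O(\eps).
$$
Put $G=J\mu(w)-J\av{\mu(w)}$. By \eqref{e:orth} and \eqref{e:res}, $\cR G=O(1/\Lambda)$.

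The last component of the new error will have to be smaller than $\theta^4$. We achieve this by a second pass, in the spirit of K\"all\'en \cite{Ka}. This is the role of $H$ in the next statement.

\begin{proposition}\label{p:stage}
Let $V=O(1/\Lambda)$ be a two-scale section such that $(\cN^{-1}(G+V))^\flat$ is solenoidal, and put $E=S_{-w}(E^0+V)$. Let $H=O(\eps)$ be a two-scale section of the form $(0,0,0,H_4)$. If all $\xi_i$ are restrictions of one field $\xi$, we allow more generally $H=\cM_\xi(g)$.

Then there is $w'$ of the form \eqref{e:f}, with the amplitudes changed by $O(\eps)$, and a two-scale field
$$
X^+=B+E+H+O(\eps/\Lambda),
$$
such that, for $U=\bigl((u+\delta w')/|u+\delta w'|\bigr)^\flat$, the fields $F(U)+\cN_U^{-1}(X^+)^\flat$ and $F(u)+\cN_u^{-1}X$ differ by a solenoidal field.
\end{proposition}

\begin{proof}
The section $H'=S_wH$ has the same form as $H$. In each patch choose one family $i$, write $\av{H'}=J\cM_{\xi_i}(\tilde g)$, and replace $g_i$ by $g_i-\tilde g$. This gives $w'=w+O(\eps)$ with $J\av{\mu(w')}=J\av{\mu(w)}-\av{H'}$.

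The section $G'=J\mu(w')-J\mu(w)+H'$ has mean zero and is $O(\eps)$. By \eqref{e:orth}, $\dv_\vt G'=O(\eps^2)$, so $\cR G'=O(\eps/\Lambda)$. Lemma \ref{l:corr} provides a corrector $V'=O(\eps/\Lambda)$ for $G'$. We add the solenoidal field $(\cN^{-1}(G+V+G'+V'))^\flat$, and note that
$$
X+G+V+G'+V'=\mu(w')+S_{w'}B+E^0+V+H'+V'.
$$
By \eqref{e:rebase}, the coordinates of the resulting field at $U$ are
$$
X^+\approx B+S_{-w'}(E^0+V+H'+V').
$$
Replacing $w'$ by $w$ in this expression costs $O(\eps/\Lambda)$.
\end{proof}

Call a two-scale field \emph{adapted} if, near each $\Omega_i^1$, it depends only on $x$ and on the phases in $\cE_i$.

\begin{lemma}\label{l:trace}
Let $\delta'=\varsigma\delta$ with $\varsigma\in\{\theta,1\}$, and let $\tau'=\kappa\tau/\Lambda$. Then $(U,\delta',\tau')$ is a scale, and $|U-u|\le C\delta$. If $f=O(a)$, then at the new scale $[f^\flat]\le C\kappa a$, and $[f^\flat]\le C\kappa\varsigma a$ if $f$ is adapted. These estimates also hold locally.
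\end{lemma}

\begin{proof}
Clearly $|U-u|\le C\delta$. Let $h$ have norm at most $1$ at the new scale. Then $|h|\le\tau'$, and the component of $h$ orthogonal to $U$ is at most $\delta'\tau'$. Hence $|h|_x\le C\kappa/\Lambda$ at the old scale, and for $x\in D_\nu$
$$
\tfrac\Lambda{\delta\tau}|\eta_\nu\cdot h|\le C\kappa\bigl(\eps+|\eta_\nu\cdot w'|+\varsigma\bigr).
$$
The right side is at most $C\kappa$. It is at most $C\kappa\varsigma$ outside the sets $\Omega^1_i$, where $w'=0$, and also on $\Omega_i^1$ if $\nu\in\cE_i$. The phases are affine in $x$, so each derivative gains a factor $C\kappa$, or $C\kappa\varsigma$ in the adapted case. For small $\kappa$ this absorbs the factor $C^k$ in the definition of $O(a)$.

Finally, $U=(u+\delta\tilde w)^\flat$ with $\tilde w=O(1)$ adapted. Thus $[U]\le C\kappa\delta(\Lambda^{-1}+\varsigma)\le\delta'$.
\end{proof}

\subsection{Directions for $d\ge4$}\label{ss:dir}

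For $d\ge4$ we always take $B=(0,\theta^2P,0,\theta^4\Gamma)$, so $\gamma=(d+1)\theta^2$. Suppose that $u\approx u(x_j)$ on the support of a patch, and let $\be_1,\dots,\be_{d-1}$ be an orthonormal basis of $u(x_j)^\perp$. Let $t\in\{1,\theta\}$. For $a<b$ put $t_{ab}=t$ if $a=1$, and $t_{ab}=1$ otherwise.

Write $J^{-1}(X-B)=(A,R,\phi,M)$ and $R_{ab}=\be_a\cdot R\be_b$. The patch carries the following $(d-1)^2$ families, with constant vectors $\bar\xi_i$ and with $\xi_i=P\bar\xi_i/|P\bar\xi_i|\approx\bar\xi_i$:
\begin{align*}
\bar\xi_i&=\frac{\be_b\pm t_{ab}\be_a}{(1+t_{ab}^2)^{1/2}},&
g_i&=\Bigl(0,\ (1+t_{ab}^2)\Bigl(\frac1{4d}\pm\frac{R_{ab}}{2t_{ab}}\Bigr),\ 0,\ \frac M{(d-1)^2}\Bigr),\\
\bar\xi_i&=\be_a,&
g_i&=\Bigl(A\cdot\be_a,\ R_{aa}-\frac{a-1+\sum_{b>a}t_{ab}^2}{2d},\ \phi\cdot\be_a,\ \frac M{(d-1)^2}\Bigr).
\end{align*}
Then $\sum_i\cM_{\xi_i}(g_i)\approx(A,R,\phi,M)$. We fix $r\le r_0/4$ so small that, for small $\theta$, the inequalities
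$$
|X-(0,P,0,\Gamma)|\le r,\qquad|R_{1b}|\le2rt\quad(b>1)
$$
imply $\dist(g_i,\mathcal K)\le r_0/2$. For $d=3$ we put $r=r_0/4$.

\section{The case $3\le d\le7$}\label{s:low}

Given a state $(u,\delta,\tau,X)$, we apply Section \ref{s:sheets} at the finer scale $(u,\delta,\eps\tau)$, with $\Lambda=1/\eps$. The patches form a $\frac1{100}$-partition for that scale. Then $Du=O(\eps\delta)$, and $u$ varies by at most $\eps\delta$ on each patch. Each family has one own phase. For each phase we fix a point $x_\nu$ common to the one or two sets $D_i$ concerned.

Once \eqref{e:dec} holds for $X$, it holds for $X+\Delta$. Since $\cR G=O(\eps)$, Lemma \ref{l:corr} gives $V=O(\eps)$. So $E=O(\eps)$ in Proposition \ref{p:stage}, and the remainder there is $O(\eps^2)$. The new length is $\tau'=\kappa\eps^2\tau=\varrho\tau$.

\begin{proposition}
Property {\rm(I)} holds for $4\le d\le7$.
\end{proposition}

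\begin{proof}
Call a state admissible if $|X-(0,P,0,\Gamma)|\le r$ and $[X]\le1$. Then (I1) is clear. For (I2) use the families of Section \ref{ss:dir} with $t=1$. Choose $\hat\eta_\nu$ orthogonal to $u(x_\nu)$ and to the vectors $\bar\xi_i$ with $\nu\in\cE_i$. These are at most three conditions, and they give \eqref{e:orth}.

Take $H=-(0,0,0,E_4)$ and $\delta'=\theta\delta$. The new section is $X'_k=\theta^{-k}(X_k^+)^\flat$. Its deviation from $(0,\Id-U\otimes U,0,\Gamma)$ comes from a two-scale field of size $O(\theta^{-3}\eps+\theta^{-4}\eps^2)=O(\kappa)$. By Lemma \ref{l:trace} the new state is admissible.
\end{proof}

For $d=3$ sheets with different directions would cross. We therefore use one direction per stage, and alternate between two orthogonal ones.

\begin{proposition}
Property {\rm(I)} holds for $d=3$.
\end{proposition}

\begin{proof}
Call a state admissible if there is a unit field $\xi\perp u$ with $[\xi]\le1$ such that
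$$
X=(0,P,0,2\Gamma+2)+E'\quad(q=0),\qquad X=(0,\theta^2P,0,0)+\cM_\xi(g)+E'\quad(q\ge1),
$$
where $\|E'\|\le\eps$, $|g-(0,1,0,\Gamma)|\le r$ and $[g]\le1$. If $u$ is null-homotopic, the bundle $u^\perp$ is trivial. If $u$ is also analytic, the bundle has an analytic unit section. This gives (I1).

For (I2) put $\eta=u\times\xi$, and let $\varsigma=1$ if $q=0$ and $\varsigma=\theta$ otherwise. Each patch carries one family, with direction $\xi$, and $\hat\eta_\nu=\eta(x_\nu)$. Since $D\xi=O(\eps)$ at the finer scale, \eqref{e:orth} holds. Take
$$
B=\bigl(0,\ \varsigma^2(\eta\otimes\eta+\theta^2\xi\otimes\xi),\ 0,\ \varsigma^4\Gamma\bigr),\qquad\gamma=\varsigma^2(1+3\theta^2).
$$
Then \eqref{e:dec} holds, with $g_i=(0,1,0,\Gamma)+O(\theta^2)$ if $q=0$ and $g_i=g+O(\theta^2)$ otherwise.

We choose $H$ so that the new state again has a single main direction. Put
$$
z=(1-\theta^2)\eta+\varsigma^{-2}E_2\eta,\qquad
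Y=\Bigl(\frac{E_1\cdot\eta}{z\cdot\eta}\,z,\ \ \varsigma^2\theta^2P+\varsigma^2\,\frac{z\otimes z}{z\cdot\eta},\ \ \frac{E_3\cdot\eta}{z\cdot\eta}\,z,\ \ \varsigma^4\Gamma\Bigr),
$$
and $H=Y-B-E$. Then $H=O(\eps)$, and $H_1\cdot\eta=0$, $H_2\eta=0$, $H_3\cdot\eta=0$. So $H$ takes values in $\cM_\xi(\R^4)$, and Proposition \ref{p:stage} gives $X^+=Y+O(\eps^2)$.

Let $\delta'=\varsigma\delta$ and $\xi'=z/|z|$. We have
$$
(\varsigma^{-k}Y_k)_k=(0,\theta^2P,0,0)+\cM_{\xi'}\bigl((0,1,0,\Gamma)+O(\kappa)\bigr).
$$
The rescaled remainder $O(\varsigma^{-k}\eps^2)$ is $O(\kappa\eps)$ for $k\le3$. For $k=4$ it is $O(\kappa)$, and we include it in the new $g_4$. Projecting $\xi'^{\,\flat}$ onto $U^\perp$ and normalizing causes only negligible changes. By Lemma \ref{l:trace} the new state is admissible.
\end{proof}

\section{The case $d\ge8$}\label{s:high}

We now take $\Lambda=\kappa^{-1}\theta^{-2}$, so that $\theta/\Lambda=\eps$ and $\kappa/\Lambda=\varrho$. An error of size $1/\Lambda$ is acceptable in the stress $X_2$, but the energy flux $X_3$ tolerates only $\eps$. The missing factor $\theta$ comes from slow variation of the data and from the choice of directions.

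\subsection{Admissible states}

A state of index $q$ now carries its history. This consists of scales $(u_j,\delta_j,\tau_j)$ for $-4\le j\le q$, with $\delta_j=\theta\delta_{j-1}$ and $\tau_j=\varrho\tau_{j-1}$, and of finite sets $I_j$. The last scale is that of the state. For $j\le0$ we put $u_j=u_0$ and $I_j=\emptyset$. For $j\ge1$, $I_j$ is the set of families used to pass from index $j-1$ to index $j$, as constructed below. Each $i\in I_j$ has its vector $\bar\xi_i$ and a function $\zeta_i:\T^d\to[0,1]$ supported in $D_i$.

The state is admissible if (A1) and (A2) hold at the $j$-th scale for $-3\le j\le q$, and (A3) and (A4) hold at the $q$-th scale, with $i\in I_q$.
\begin{enumerate}
\item[(A1)] $|u_j-u_{j-1}|\le\delta_{j-1}/(2\kappa)$. There is a function $c_j$ with $\|c_j\|\le2$ such that $u_j-c_ju_{j-1}$ is a multiple of $\bar\xi_i$ where $\zeta_i=1$, $i\in I_j$, and vanishes elsewhere.
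\item[(A2)] $[\zeta_i]\le\theta$ for $i\in I_j$, and the supports of these functions have mutual distances larger than $1$.
\item[(A3)] $\sL=\sum_i\bar\xi_i\otimes\omega_i+\sL'$, with $\|\sL'\|\le\theta$, $\|\omega_i\|\le1$, $\omega_i\perp\bar\xi_i$, and $\omega_i=0$ where $\zeta_i<1$. Moreover $\|\sa\|\le\theta$, and $|\bar\xi_i\cdot u|\le\theta^{20}$ on $\supp\zeta_i$.
\item[(A4)] $X=(0,P,0,\Gamma)+E'$, with $|E'|\le r$, $[E']\le\theta$ and $|E_1'|\le\theta$. On $\supp\zeta_i$ we have $|E'_2\bar\xi_i|\le r\theta$ and $[E_2'\bar\xi_i]\le\theta^2$.
\end{enumerate}
Since $I_0$ is empty, (I1) is clear. It remains to prove (I2). By (A1), the norms at consecutive scales satisfy
\begin{equation}\label{e:cmp}
|h|_{x,j-1}\le\kappa\theta^2\,|h|_{x,j}.
\end{equation}

\subsection{The configuration}

Let $\rho=\kappa\theta^7$. For $q-3\le j\le q$, supplement $(\zeta_i)_{i\in I_j}$ by the function $1-\sum_{i\in I_j}\zeta_i$, which gets the label $0$. The patches are the nonzero products
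$$
\varphi=\psi\,\zeta_{i_{q-3}}\zeta_{i_{q-2}}\zeta_{i_{q-1}}\zeta_{i_q},\qquad i_j\in I_j\cup\{0\},
$$
where $\psi$ runs through a $\rho$-partition for the scale $q-4$. Since $(\kappa\theta^2)^4/\rho\le\theta$, \eqref{e:cmp} and (A2) give $D\varphi=O(\theta)$ at the $q$-th scale.

To bound the overlap, let $S$ have diameter at most $\rho$ at the scale $q-4$, and hence at all earlier scales. Let $n_j$ count the $i\in I_j$ for which $\supp\zeta_i$ meets $S$, and let $p_j$ count the patches built at index $j$ whose support meets $S$. By (A2), $n_j\le1$ for $j\le q-4$. Also
$$
p_j\le N_0\prod_{l=j-3}^j(1+n_l),\qquad n_{j+1}\le d^2p_j .
$$
Five applications bound $p_q$ by a number $N$ that depends only on $d$.

On the support of a patch, $u$ varies by at most $C\theta^{-5}\delta$, by (A1). So Section \ref{ss:dir} applies. If $i_q=0$, we take $t=1$ and any basis, and we put $\xi_*=\omega_*=0$. Otherwise we put $\xi_*=\bar\xi_{i_q}$ and $\omega_*=\omega_{i_q}$, and we take $t=\theta$ and a basis with $\be_1\approx\xi_*$. By (A4), the decomposition \eqref{e:dec} holds for $X$, and hence for $X+\Delta$, with $Dg_i=O(\theta)$. So all derivatives of $f_i$ which involve $x$ are $O(\theta)$.

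If $i_q\ne0$, every $\bar\xi_i$ in the patch is either $\be_1$ or orthogonal to $\xi_*$ up to $O(\theta)$. By (A3) we get, in both cases,
\begin{equation}\label{e:neutral}
\sL=\xi_*\otimes\omega_*+O(\theta),\qquad\tr\sL=O(\theta),\qquad(\xi_*\cdot\xi_i)(\omega_*\cdot\xi_i)=O(\theta)\qquad\text{on }D_i .
\end{equation}

Each family has two own phases. For a phase $\nu$, take a point $x_\nu$ common to the sets $D_i$ with $\nu\in\cE_i$. We choose $\hat\eta_\nu$ orthogonal to
\begin{itemize}
\item the vector $u_{q-4}(x_\nu)$;
\item the vectors $\bar\xi_i$ with $\nu\in\cE_i$;
\item the vectors $\bar\xi_{i_j}$, for the nonzero labels $i_j$ of the patches of these families.
\end{itemize}
By (A2), two intersecting patches cannot have different nonzero labels at the same level $j$. So there are at most seven conditions for a shared phase and at most six for the own phases. They can be met because $d\ge8$.

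Where $\varphi_i>0$, (A1) gives, for $\nu\in\cE_i$,
$$
\hat\eta_\nu\cdot u=c_qc_{q-1}c_{q-2}c_{q-3}\ \hat\eta_\nu\cdot\bigl(u_{q-4}-u_{q-4}(x_\nu)\bigr).
$$
We have $\rho\,\delta_{q-4}=\eps\delta$ and $(\kappa\theta^2)^4\delta_{q-4}\le\eps\delta$, so this is $O(\eps\delta)$. Also $\hat\eta_\nu\cdot\xi_i\approx0$. Thus \eqref{e:orth} holds.

\subsection{Rerouting fluxes}

Fix cut-off functions $\zeta_i^\circ$ and $\zeta_i'$ with values in $[0,1]$, each a product of Gevrey functions of $\varphi_i$ and of the phases in $\cE_i$. The first equals $1$ on $\Omega_i^1$ and is supported in $\Omega_i^2$. The second equals $1$ near $\Omega_i^3$ and is supported in $\Omega_i^4$.

A vector $h\in\R^d$ acts on $\vt$ by adding $(\eta_\nu\cdot h)_\nu$, and this action is generated by $\nabla_\vt$. Let $\nu_1,\nu_2$ be the own phases of $i$. Complete $e_1=\hat\eta_{\nu_1}$ and $e_2=\hat\eta_{\nu_2}$ to an orthonormal basis $(e_a)$ of $\R^d$, and put $\partial_a=e_a\cdot\nabla_\vt$. Let $\Omega_i^*$ be swept out from $\Omega_i^5\cap\{\vt_{\nu_1}=\vt_{\nu_2}=0\}$ by the vectors $s_1e_1+s_2e_2$ with $\lambda_{\nu_a}|s_a|\le5/4$. These vectors change the shared phases by less than $1/20$, so $\Omega_i^4\subset\operatorname{int}\Omega_i^*\subset\Omega_i^6$.

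On $\Omega_i^*$ let $\mathcal I_a$, for $a=1,2$, denote integration along $e_a$ starting from $\{\vt_{\nu_a}=0\}$. Then $\partial_a\mathcal I_a$ is the identity, and $\mathcal I_a$ commutes with $\partial_b$ for $b\ne a$. It preserves the bounds $O(\cdot)$ and does not create dependence on phases outside $\cE_i$.

\begin{lemma}\label{l:cut}
Let $Y=O(a)$ be a two-scale field of vectors, or of symmetric matrices, on $\Omega_i^*$, with $\nabla_\vt\cdot Y=0$. Then there is a field $K=O(a)$ of the same type, supported in $\Omega^4_i$ and equal to $Y$ near $\Omega_i^3$, with $\nabla_\vt\cdot K=0$ and $\av K=0$.
\end{lemma}

\begin{proof}
Put $\cD_{ab}=e_a\partial_b-e_b\partial_a$. For any scalar $\Psi$, the fields $\cD_{ab}\Psi$ and $(\cD_{ab}\odot\cD_{a'b'})\Psi$ are divergence-free. It suffices to write $Y$ as a sum of such fields, and then to multiply each potential $\Psi$ by $\zeta_i'$.

If $Y$ is a vector, then $Y-\sum_{a\ge2}\cD_{a1}\mathcal I_1Y_a=\psi e_1$ with $\partial_1\psi=0$, and $\psi e_1=\cD_{12}\mathcal I_2\psi$.

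If $Y$ is a symmetric matrix, define successively
\begin{align*}
Y'&=Y-\textstyle\sum_{a,b\ge2}(\cD_{a1}\otimes\cD_{b1})\,\mathcal I_1^2Y_{ab},\\
Y''&=Y'-\textstyle\sum_{a\ge3}(\cD_{12}\odot\cD_{a2})\,\mathcal I_2^2Y'_{1a},\\
Y'''&=Y''+(\cD_{12}\otimes\cD_{12})\,\mathcal I_1\mathcal I_2Y''_{12}.
\end{align*}
All three are symmetric and divergence-free. We have $Y'_{ab}=0$ for $a,b\ge2$, hence $\partial_1Y'_{1a}=0$ for $a\ge2$. Therefore $Y''$ has only the entries $Y''_{11}$ and $Y''_{12}=Y''_{21}$, and $\partial_1Y''_{12}=0$. Finally $Y'''=\psi\,e_1\otimes e_1$ with $\partial_1\psi=0$, and this equals $(\cD_{12}\otimes\cD_{12})\mathcal I_2^2\psi$.
\end{proof}

\begin{proposition}
Property {\rm(I)} holds for $d\ge8$.
\end{proposition}

\begin{proof}
{\bf Step 1: The residual.} Let $s=\cR G$, which has mean zero. Apply $\cR$ to $J\mu(f_i\xi_i)$. The derivatives in $\vt$ contribute $O(\eps)$, by \eqref{e:orth}. The derivatives in $x$ contribute $O(\theta/\Lambda)=O(\eps)$. The terms with $\sa$, $\tr\sL$ and $\xi_i\cdot\sL\xi_i$ are $O(\eps)$, by (A3) and \eqref{e:neutral}. Only $\Lambda^{-1}f_i\sL\xi_i$ remains. Moreover $\av w=O(\theta)$ by (A4). Hence
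$$
s=\Lambda^{-1}(0,\sL w,0)+O(\eps).
$$
On $\Omega_i^6$ the field $s$ depends only on $x$ and the phases in $\cE_i$, and there
\begin{equation}\label{e:s2}
s_2=\Lambda^{-1}(\omega_*\cdot\xi_i)f_i\,\xi_*+O(\eps).
\end{equation}

\smallskip
{\bf Step 2: An adapted corrector.} By \eqref{e:dio} and Fourier series, there is a field of mean zero
$$
V^0=\bigl(O(\eps),\,O(1/\Lambda),\,O(\eps),\,0\bigr)\qquad\text{with}\quad\dv_\vt V^0=-s .
$$
Its second component is symmetric. For the moment we do not require orthogonality to $u$. On $\Omega_i^*$ the same equation has the solution
$$
V^i=-\bigl(e_1\mathcal I_1s_1,\ \ e_1\odot\mathcal I_1s_2-e_1\otimes e_1\,\mathcal I_1(\nabla_\vt\cdot\mathcal I_1s_2),\ \ e_1\mathcal I_1s_3,\ \ 0\bigr).
$$
It satisfies the same bounds and depends only on $x$ and the phases in $\cE_i$. All $\eta_\nu$ with $\nu\in\cE_i$ are orthogonal to $\xi_*$. So \eqref{e:s2} gives
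$$
V^i_2=-\Lambda^{-1}(\omega_*\cdot\xi_i)(\mathcal I_1f_i)\ e_1\odot\xi_*+O(\eps).
$$
Since $e_1\perp\xi_*$ and $e_1\cdot\xi_i\approx0$, \eqref{e:neutral} yields
\begin{equation}\label{e:good}
V_2^i\xi_i=O(\eps),\qquad\tr V_2^i=O(\eps).
\end{equation}

Apply Lemma \ref{l:cut} to the components of $V^0-V^i$, and call the result $K_i$. Let $\hat V$ be the orthogonal projection of $V^0-\sum_iK_i$ onto $\mathcal X_u$. Then $\av{\hat V}=0$, and $\dv_\vt\hat V\approx-s$ because $P\eta_\nu\approx\eta_\nu$. The section $\hat V$ satisfies the same bounds as $V^0$. It is adapted, and it satisfies \eqref{e:good} on $\Omega_i^3$.

By \eqref{e:res}, $\cR(G+\hat V)=O(\Lambda^{-2})$. Lemma \ref{l:corr} therefore gives a section $V=\hat V+O(\kappa^2\theta^4)$ as required in Proposition \ref{p:stage}.

\smallskip
{\bf Step 3: The new error.} We have $E=\hat E+O(\kappa^2\theta^4)$, where $\hat E=S_{-w}(E^0+\hat V)$ is adapted. By \eqref{e:S} and \eqref{e:good},
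$$
\hat E=(0,\hat V_2,0,0)+O(\eps).
$$
In particular $E_4=O(\eps)$. Apply Proposition \ref{p:stage} with $H=-(0,0,0,E_4)$, and put $\delta'=\theta\delta$. Since $\eps/\Lambda=\kappa^2\theta^5$, the new error $E'$ in (A4) is
$$
E_k'=\theta^{-k}\bigl(\hat E_k+O(\kappa^2\theta^4)\bigr)^\flat\quad(k\le3),\qquad E_4'=O(\kappa^2\theta)^\flat .
$$
Lemma \ref{l:trace} gives $|E'|\le C\kappa$, $|E_1'|\le C\kappa\theta^2$ and $[E']\le C\kappa^2\theta$.

Let $I_{q+1}$ be the set of present families, and put $\zeta_i=(\zeta_i^\circ)^\flat$. On $\Omega_i^3$ we have $\hat E_2\bar\xi_i=O(\eps)$. Hence $|E_2'\bar\xi_i|\le C\kappa\theta$ and $[E_2'\bar\xi_i]\le C\kappa^2\theta^2$ on $\supp\zeta_i$. For small $\kappa$ this proves (A4).

\smallskip
{\bf Step 4: The remaining conditions.} Condition (A1) follows from the formulas for $U$ and $\xi_i$, with $c_{q+1}=1+O(\delta)^\flat$.

The functions $\zeta_i^\circ$ and $\zeta_i'$ are adapted, so $[\zeta_i]$ and $[\zeta_i'^{\,\flat}]$ are at most $\theta$ at the new scale. Moreover $\zeta_i'^{\,\flat}$ equals $1$ on $\supp\zeta_i$ and vanishes on the other supports. This gives (A2).

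For (A3) write $U=\tilde U^\flat$ and $\tilde U=u+\delta\tilde w$. Then $\tilde w\approx\sum_if_i'\bar\xi_i$, where $f_i'$ are the sheets of $w'$. The new gradient is
$$
\tau'\nabla U=\kappa\delta^{-1}(\tilde\nabla\tilde U)^\flat=\sum_i\bar\xi_i\otimes\kappa(\nabla_\vt f_i')^\flat+O(\kappa/\Lambda)^\flat .
$$
So we can take $\omega_i=\kappa(\nabla_\vt f_i')^\flat$, which is orthogonal to $\bar\xi_i$. Next, $\tilde w\cdot\nabla_\vt\tilde w\approx0$, and $\tilde D$ gains a factor $1/\Lambda$ by \eqref{e:orth}. Hence the new acceleration is
$$
\frac{\tau'}{\delta'}(U\cdot\nabla)U=\frac\kappa{\theta\delta}\bigl((\tilde D+\tilde w\cdot\tilde\nabla)\tilde U\bigr)^\flat=O\Bigl(\frac\kappa{\theta\Lambda}\Bigr)^\flat=O(\kappa^2\theta)^\flat .
$$
Finally $|\bar\xi_i\cdot U|\le C\theta^{-5}\delta\le\theta^{20}$ on $D_i$. Together with Lemma \ref{l:trace}, these bounds give (A3).
\end{proof}

This completes the proofs of Theorems \ref{t:gen} and \ref{t:main}.

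\section{Failure of the $h$-principle}

\begin{proof}[Proof of Theorem \ref{t:fail}]
In both cases suppose that there is a sequence of such fields $v_k\to v_0$ in $H^{-1}$. It is bounded, so it also converges weakly in $L^2$.

\smallskip
{\bf (i).} We use the argument of Constantin, E and Titi \cite{CET}. Let $v=v_k$, and let a subscript $\ell$ denote mollification at length $\ell$. Then
$$
\dv\bigl((p_\ell+\tfrac12|v_\ell|^2)v_\ell\bigr)=v_\ell\cdot\dv\bigl(v_\ell\otimes v_\ell-(v\otimes v)_\ell\bigr).
$$
The commutator on the right is bounded by a multiple of $\ell^{2\alpha}$, and $\nabla v_\ell$ by a multiple of $\ell^{\alpha-1}$. Since $\alpha>1/3$, the right side tends to zero in distributions. Thus $v_k\cdot\nabla(p+e/2)=0$, and in the limit $v_0\cdot\nabla(p+e/2)=0$. By \eqref{e:pressure},
$$
p+\tfrac12e=\bigl(p_0+\tfrac12|v_0|^2\bigr)+\bigl(\tfrac12-\tfrac1d\bigr)(e-|v_0|^2).
$$
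The first term is constant along $v_0$, by Bernoulli's law. Since $d\ge3$, we obtain $v_0\cdot\nabla(e-|v_0|^2)=0$, contrary to the hypothesis.

\smallskip
{\bf (ii).} We use the standard stability argument for the eikonal equation. Lift to $\R^2$ and write $v_k=\nabla^\perp\psi_k$, with $\psi_k\in C^1$ and $\psi_k(0)=0$. The $\psi_k$ are uniformly Lipschitz, so they converge locally uniformly to the stream function $\psi_0$ of $v_0$. The function $\psi_k-\psi_0+|x|^2$ attains its minimum over the closed unit disc at a point $x_k$, and $x_k\to0$. For large $k$ we thus have $\nabla\psi_k(x_k)=\nabla\psi_0(x_k)-2x_k$. Taking squared norms and passing to the limit gives $e(0)=|v_0(0)|^2$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} A.~Choffrut and L.~Sz\'ekelyhidi Jr., \emph{Weak solutions to the stationary incompressible Euler equations}, SIAM J. Math. Anal. 46 (2014), 4060--4074.

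\bibitem{CET} P.~Constantin, W.~E and E.~S.~Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{DaS} S.~Daneri and L.~Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017), 471--514.

\bibitem{DK} C.~De Lellis and H.~Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE 15 (2022), 2003--2059.

\bibitem{DS09} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009), 1417--1436.

\bibitem{DS10} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem{DS13} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013), 377--407.

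\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as and D.~Peralta-Salas, \emph{Steady 3d Euler flows via a topology-preserving convex integration scheme}, arXiv:2501.13632.

\bibitem{Gr} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Hu} A.~Huang, \emph{Weak solutions to the steady incompressible Euler equations with source terms}, arXiv:2405.08390.

\bibitem{Is18} P.~Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018), 871--963.

\bibitem{Is22} P.~Isett, \emph{Nonuniqueness and existence of continuous, globally dissipative Euler flows}, Arch. Ration. Mech. Anal. 244 (2022), 1223--1283.

\bibitem{Ka} A.~K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978), 29--50.

\bibitem{Ra} B.~Rai\c t\u a, \emph{Potentials for $\mathcal A$-quasiconvexity}, Calc. Var. Partial Differential Equations 58 (2019), article 105.

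\bibitem{Ro} L.~Rodino, \emph{Linear Partial Differential Operators in Gevrey Spaces}, World Scientific, 1993.

\bibitem{Ti} R.~Tione, \emph{Rigidity of shear flows of the Euler equations in the plane}, arXiv:2603.03153.

\end{thebibliography}

\end{document}
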